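# Acylindrical hyperbolic 3-manifolds with limit sets thinner than the Apollonian gasket

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convex cocompact acylindrical hyperbolic 3-manifold whose limit set has smaller Hausdorff dimension than the Apollonian gasket (1.3056…). This disproves a conjecture of Douba, Sambarino and Vargas Pallete. We also prove that every such limit set has dimension greater than 1.276. This follows from an inequality between dimension and renormalized volume, which makes the main lower bound of Canary, Minsky and Taylor quantitative. Finally, the structure with totally geodesic boundary, which those authors expected to minimize dimension, can have dimension near 2 while another structure on the same manifold has dimension below 1.31.

## 1. Introduction

Write δ(N) for the Hausdorff dimension of the limit set of a hyperbolic 3-manifold N. For a compact orientable hyperbolizable 3-manifold M, let D(M) be the infimum of δ over complete hyperbolic structures on its interior. Canary, Minsky and Taylor [CMT] determined when D(M) = 1. If ∂M is incompressible, then D(M) > 1 exactly when the double 2M has positive simplicial volume. Their proof is by compactness and gives no explicit bound.

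Call M *acylindrical* if its boundary is nonempty, incompressible and consists of surfaces of genus at least two, and M contains no essential annulus. Such an M has a unique convex cocompact structure N_geod whose convex core has totally geodesic boundary. Put

$$\delta_*=\inf\{\delta(N): N\text{ convex cocompact and acylindrical}\}.$$

Let α = 1.3056867… be the dimension of the Apollonian gasket [Bo, VW]. There are two predictions about minimizers.

1. D(M) = δ(N_geod) for acylindrical M [CMT, §7].
2. δ\* = α, conjectured by Douba, Sambarino and Vargas Pallete [DSV].

**Previous results.** The analogues of both predictions for volume are true. The structure N_geod minimizes convex core volume (Storm [St]) and renormalized volume V_R (Bridgeman–Brock–Bromberg [BBB], and independently Vargas Pallete). Among manifolds with geodesic boundary, the ratio of volume to boundary area is smallest for cusped manifolds with Apollonian limit set (Miyamoto [Mi]).

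For dimension, Dehn filling of these cusped manifolds gives δ\* ≤ α. Larman's theorem on disc packings [La] gives δ(N_geod) ≥ 1.03. I know of no earlier proof that δ\* > 1. Canary's bound λ₀ ≤ 4π|χ(∂M)|/vol(core) on the bottom of the spectrum [Ca] is informative only for large cores. Vargas Pallete and Viana [VV] used V_R to bound the Cheeger constant.

**Theorem A.** *We have* 1.276 < δ\* < α.

The lower bound comes from a general inequality. Define an increasing function on (0,2) by

$$\Phi(d)=\frac{d-1}{d(2-d)}+\frac12\log\frac d{2-d}.$$

**Theorem B.** *Every non-elementary convex cocompact hyperbolic 3-manifold N with nonempty conformal boundary X satisfies*

$$V_R(N)\le \pi|\chi(X)|\,\Phi(\delta(N)).$$

*Consequently, if ∂M is nonempty, incompressible and consists of surfaces of genus at least two, then*

$$\Phi(D(M))\ge \frac{v_3\|2M\|}{2\pi|\chi(\partial M)|}.\tag{1}$$

Here v₃ is the volume of the regular ideal tetrahedron, and ‖·‖ is simplicial volume. We normalize V_R to vanish on Fuchsian closed surface groups. In particular, δ(N) < 1 forces V_R(N) < 0.

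**Theorem C.** *For every η > 0 there is an acylindrical M with δ(N_geod) > 2 − η and D(M) < α + η.*

By Theorem A, the constant α in Theorem C cannot be lowered by 0.03. The preprint [DSV] concerns local minimality of N_geod, and I have had access only to an excerpt containing the conjecture above. I therefore claim no priority for the bare failure of prediction 1. The point of Theorem C is the size of the failure.

The upper bound in Theorem A has two steps. First we open one cusp of the Apollonian orbifold to a geodesic of length ℓ and double across it. This raises λ₀ by an amount of order at least ℓ^{2α−1}, against errors O(ℓ²), so the dimension drops because α < 3/2. (The same threshold occurs for parabolic Julia sets [HZ].) The resulting orbifold contains an essential annulus. We then destroy the annulus by two modifications, placed so sparsely that the gain survives.

We do not determine δ\*. The examples for Theorem A are deformations of structures with geodesic boundary, and we do not decide whether δ(N_geod) ≥ α always holds.

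## 2. Preliminaries

Discrete groups may have torsion and may reverse orientation. Let λ₀(Γ) be the bottom of the spectrum of ℍ³/Γ. For a reflection group, this is the bottom of the Neumann spectrum of its chamber. We use the following facts about geometrically finite groups [Su1, Su2, LP].

- λ₀ = δ(2−δ) if δ ≥ 1, and λ₀ = 1 otherwise. Both numbers are unchanged on passing to finite index.
- There is a positive invariant eigenfunction with eigenvalue λ₀.
- If λ₀ < 1, this eigenfunction is square integrable and unique up to scale, and λ₀ is a simple isolated eigenvalue.

Put λ_A = α(2−α).

For an open subset U of a hyperbolic orbifold, λ₀(U) is the infimum of the Rayleigh quotients of functions supported in U. If U carries a positive eigenfunction with eigenvalue λ, then λ₀(U) ≥ λ. If U is isometric to an open subset of ℍ³/G, then λ₀(U) ≥ λ₀(G). The next lemma is the standard IMS localization argument.

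**Lemma 2.1.** *If every ball of radius R in Y lies in one of the open sets U₁,…,U_m, then λ₀(Y) ≥ min λ₀(U_i) − m/R².*

*Proof.* Put φ_i = min(R, dist(·, Y∖U_i)) and χ_i = φ_i/(∑φ_j²)^{1/2}. Then ∑χ_i² = 1 and ∑|∇χ_i|² ≤ m/R². Now use

$$\int|\nabla f|^2=\sum_i\int|\nabla(\chi_if)|^2-\int f^2\sum_i|\nabla\chi_i|^2.\qquad\square$$

### Disc patterns

Each closed round disc in the sphere bounds a half-space. The *polyhedron* of a family of discs is the complement of the corresponding open half-spaces. The *angle* between two discs is the dihedral angle of this polyhedron, so external tangency has angle 0.

Let H be a torsion-free convex cocompact group, possibly trivial. A *pattern* for H is an invariant family 𝒟 of discs in the domain of discontinuity Ω(H), with finitely many orbits. We require that all angles be 0 or submultiples of π, and that no three closed half-spaces meet. A *gap* is a component of the complement of the discs in Ω(H).

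Let Γ(H,𝒟) be generated by H and the reflections in the circles. By Poincaré's polyhedron theorem [EP], it is discrete and is the semidirect product of the Coxeter group of 𝒟 with H. Its quotient is the polyhedron modulo H.

If there are no tangencies, Γ(H,𝒟) is convex cocompact. Up to the group action, each component of its domain of discontinuity is then tiled by the images of one gap under the group generated by reflections in its sides. If that gap is a compact geodesic polygon in the hyperbolic metric of a round disc, the component is this round disc.

**Lemma 2.2.** *Let 𝒟_k be patterns for H converging, disc by disc, to a pattern 𝒟 whose angles are all 0 or π/2. Suppose that the right angles persist in 𝒟_k and the tangencies become positive angles. Then*

$$\liminf_k\lambda_0(\Gamma(H,\mathcal D_k))\ge\lambda_0(\Gamma(H,\mathcal D)).$$

*Proof.* Work in the compact manifold N̄ = (ℍ³∪Ω(H))/H. Let Y_k and Y be the quotient polyhedra, and fix R. At each tangency point choose upper half-space coordinates x centered there. Choose s so small that the half-balls |x| ≤ s are embedded, disjoint, and each meet only two walls.

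Let U₁ be the part of Y_k in the half-balls |x| < s. Let U₂ be the part outside all the half-balls |x| ≤ e^{−2R}s. Every R-ball lies in one of these sets. Each component of U₁ is an open subset of the quotient of ℍ³ by a finite dihedral group, so λ₀(U₁) ≥ 1.

Away from the tangency points, the walls are transverse to each other and to ∂N̄, and they converge smoothly. By isotopy extension, there are diffeomorphisms of N̄ that tend to the identity in C¹ and carry U₂ onto relatively open subsets of Y. The hyperbolic metric is conformally compact, so these maps are (1+o(1))-bilipschitz. Hence liminf λ₀(U₂) ≥ λ₀(Y). Apply Lemma 2.1 and let R → ∞. ∎

**Lemma 2.3.** *Let Γ and Γ′ be isomorphic convex cocompact groups. Suppose that Ω(Γ′) has more than two components and all are round discs. Then some acylindrical M has δ(N_geod) = δ(Γ′) and a convex cocompact structure of dimension δ(Γ).*

*Proof.* By Selberg's lemma, pass to corresponding finite-index subgroups that are torsion-free and preserve orientation. The convex core M of ℍ³/Γ′ has totally geodesic boundary, so it is acylindrical. The compact manifold (ℍ³∪Ω(Γ))/Γ is irreducible and homotopy equivalent to M. Since M is acylindrical, Johannson's theorem [Jo] shows that they are homeomorphic. ∎

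## 3. Dimension and renormalized volume

Let N = ℍ³/Γ be as in Theorem B. Let e^φ|dz| be the hyperbolic metric on Ω(Γ), and let A = 2π|χ(X)| be the area of X.

Write ν_x|dz| for the visual metric of curvature 1 seen from x ∈ ℍ³. The Epstein map sends (z,r) to the point x = Ep(z,r) for which ν_x and e^{r+φ} agree to first order at z. We use the following standard facts [Ep, KS, BBB].

The curves r ↦ Ep(z,r) are unit-speed geodesics normal to the surfaces Ep(·,r). With s = 2|φ_zz − φ_z²|e^{−2φ}, the Jacobian of Ep with respect to hyperbolic area times dr is

$$(\cosh r+se^{-r})(\cosh r-se^{-r}).\tag{2}$$

For large r, the surface Ep(·,r) bounds a compact convex set N_r ⊂ N, and its outward normal rays foliate the complement. By definition,

$$V_R=\operatorname{vol}N_r-\tfrac12\int_{\partial N_r}\mathsf H-\tfrac12Ar,$$

where 𝖧 is the average of the principal curvatures. By (2), this gives

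$$\operatorname{vol}N_r=V_R+A\int_0^r\cosh^2t\,dt+o(1).\tag{3}$$

For small r the Epstein surfaces need not be embedded. We replace them by the level sets of

$$\rho(x)=\max_{z\in\Omega}\bigl(\log\nu_x(z)-\varphi(z)\bigr).$$

The maximum exists because the hyperbolic metric blows up at ∂Ω. The function ρ is Γ-invariant. It is 1-Lipschitz, being a supremum of Busemann functions.

**Lemma 3.1.** *For large r we have N_r = {ρ ≤ r}. The push-forward under ρ of the volume of N is at most A cosh²r dr on the whole real line.*

*Proof.* A point outside N_r is Ep(z,r′) for some r′ > r, so ρ > r there. Conversely, each open horoball {x : log ν_x(z) − φ(z) > r} lies beyond a support plane of the lift of N_r. This proves the first claim.

Suppose that ρ(x) = r and the maximum is attained at z. Then x = Ep(z,r). At z, the function ψ = φ − log ν_x satisfies

$$4\psi_{z\bar z}=e^{2\varphi}(1+e^{2r}),\qquad \psi_{zz}=\varphi_{zz}-\varphi_z^2.$$

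Its Hessian therefore has eigenvalues e^{2φ+r}(cosh r ± se^{−r}). Both are nonnegative, since ψ has a minimum at z. So at every such pair (z,r), the Jacobian (2) lies in [0, cosh²r]. These pairs map onto N, and the area formula proves the second claim. ∎

**Proof of Theorem B.** Write δ = 1+ε, λ = 1−ε² and w = artanh ε. The Patterson–Sullivan measure m gives a positive function u(x) = ∫(ν_x/ν_o)^δ dm on N, with Δu = −λu and |∇log u| ≤ δ. Thus Z = −∇log u satisfies

$$\operatorname{div}Z=\lambda+|Z|^2,\qquad |Z|\le\delta.$$

Define f(r) = e^{−εr}/cosh r for r ≥ −w, and extend it by the constant f₀ = f(−w) for r ≤ −w. On r ≥ −w we have

$$f'=-(\varepsilon+\tanh r)f,\qquad (f'\cosh^2r)'=-\lambda f\cosh^2r.$$

So f is C¹ and nonincreasing. The function g = λf² − f′² satisfies g ≤ λf₀², with equality for r ≤ −w. Also

$$\int_{-w}^Rg\cosh^2r\,dr=e^{-2\varepsilon R}(\varepsilon+\tanh R).$$

Completing the square gives div(f(ρ)²Z) ≥ g(ρ) almost everywhere. Since ∂N_R has area at most A cosh²R, the divergence theorem yields

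$$\int_{N_R}g(\rho)\le(1+\varepsilon)Ae^{-2\varepsilon R}.$$

Lemma 3.1, applied to the nonnegative function λf₀² − g, yields

$$\int_{N_R}g(\rho)\ge\lambda f_0^2\Bigl(\operatorname{vol}N_R-A\int_{-w}^R\cosh^2r\,dr\Bigr)+Ae^{-2\varepsilon R}(\varepsilon+\tanh R).$$

Since ε > −1, we have e^{−2εR}(1−tanh R) → 0. Comparing the two inequalities and using (3), we obtain

$$V_R\le A\int_0^w\cosh^2r\,dr=\frac A2\Phi(\delta).$$

This is the first assertion.

For M as in the second assertion, every convex cocompact structure satisfies V_R ≥ v₃‖2M‖/2 [BBB]. It remains to note that such structures suffice to compute D(M). Geometrically infinite structures have dimension 2 [BJ]. Geometrically finite structures on M are strong limits of convex cocompact ones ([BBES, §5]; see also [FPS, Theorem 4.1]). Dimension is continuous under strong convergence when M is not a handlebody [CT]. This proves (1). ∎

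**The lower bound in Theorem A.** For acylindrical M, the number v₃‖2M‖/2 is the volume of the convex core of N_geod. By [Mi] it is at least v₈|χ(∂M)|/2, where v₈ = 3.66386… is the volume of the regular ideal octahedron. Hence

$$\Phi(\delta_*)\ge \frac{v_8}{2\pi}=0.5831\ldots>0.5821\ldots=\Phi(1.276).\qquad\square$$

## 4. Opening an Apollonian cusp

In upper half-space coordinates (x,y,t), let

$$T_0=\{|x|\le\tfrac12,\ x^2+y^2+t^2\ge|y|\}.$$

Its four walls are mutually tangent, and the limit set of its reflection group is an Apollonian gasket. So λ₀(T₀) = λ_A.

For small ℓ > 0, put h = sinh(ℓ/2) and

$$T_\ell=\{\xi\in\mathbb H^3:\ \xi_1\ge0,\ \ e^{-\ell/2}\le|\xi|\le e^{\ell/2},\ \ |\xi-(1,\pm h,0)|\ge h\}.$$

The two small hemispheres are tangent to each other and to both concentric hemispheres. The plane ξ₁ = 0 is orthogonal to the concentric ones. Thus T_ℓ is also the chamber of a reflection group.

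**Proposition 4.1.** *For all sufficiently small ℓ > 0, we have λ₀(T_ℓ) > λ_A.*

*Proof.* The only numerical input is 1 < α < 3/2. Introduce coordinates on T_ℓ by

$$\xi=e^{\ell x}(J,\ell y,\ell t),\qquad R=\sqrt{y^2+t^2},\qquad J=\sqrt{1-\ell^2R^2}.$$

Then T_ℓ is given by

$$|x|\le\tfrac12,\qquad R\le 1/\ell,\qquad 2\ell^{-2}(\cosh\ell x-J\pm h\ell y)\ge0,$$

and its metric is

$$t^{-2}\bigl(dx^2+dy^2+dt^2+\ell^2R^2J^{-2}dR^2\bigr).$$

On bounded sets, the wall equations and the numerator of the metric are smooth functions of ℓ². At ℓ = 0 they become those of T₀.

Call {R ≤ 2} the *body* and {R ≥ 2} the *neck*. The small hemispheres lie in R ≤ 2h/ℓ < 2. On H¹(T_ℓ) consider

$$Q_\ell(f)=\int_{T_\ell}\bigl(|\nabla f|^2-\lambda_Af^2\bigr)=Q_\ell^{\rm body}(f)+Q_\ell^{\rm neck}(f).$$

**Step 1: the body.** We construct a (1+O(ℓ²))-bilipschitz map Ψ from the body of T₀ to that of T_ℓ, equal to the identity near R = 2.

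Put τ = ℓ². Near each of the five tangency points, the two walls are graphs over a vertical plane with coordinates (b,t). Their difference is even in t and has a nondegenerate minimum of value zero at a point (b_τ,0). So it has the form

$$a_1(b,\tau)(b-b_\tau)^2+a_2(b,t,\tau)t^2,$$

with a₁ and a₂ smooth and positive. Take as coordinates √a₁·(b−b_τ), √a₂·t, and the height above the first wall. In these coordinates, both walls and the plane t = 0 are independent of τ.

Away from the tangency points, the walls are disjoint and transverse to t = 0. Thus near every point of the closed body there is a smooth vector field ∂_τ + Z, with Z spatial, tangent to the moving walls and to t = 0. Near R = 2 we take Z = 0.

Patch these fields by a partition of unity. The flow gives a diffeomorphism Ψ that is O(ℓ²)-close to the identity in C¹ and preserves t = 0. Hence (t∘Ψ)/t = 1+O(ℓ²), which gives the bilipschitz bound.

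**Step 2: separation of variables in the neck.** Put y = R tanh σ and t = R/cosh σ. The metric becomes

$$d\sigma^2+\cosh^2\!\sigma\;R^{-2}(dx^2+J^{-2}dR^2),$$

and so

$$Q_\ell^{\rm neck}(f)=\iiint\Bigl[\frac{\cosh^2\sigma}{R^2}(f_\sigma^2-\lambda_Af^2)+f_x^2+J^2f_R^2\Bigr]\frac{d\sigma\,dx\,dR}J.$$

This form is equivalent to the squared H¹ norm on the neck, because λ_A < 1 and ∫f_σ² cosh²σ dσ ≥ ∫f² cosh²σ dσ.

On L²(dσ), the form ∫(e′² − λ_A e²)cosh²σ dσ has a complete system of eigenfunctions

$$e_m=(\cosh\sigma)^{-\alpha}\,C_m^{(\alpha-1/2)}(\tanh\sigma),\qquad m\ge0,$$

with eigenvalues (α+m)(α+m−1). Here the C_m are Gegenbauer polynomials. Expand f in the normalized products of e_m(σ) and cos πn(x+½), for m,n ≥ 0. Then

$$Q_\ell^{\rm neck}(f)=\sum_{m,n}\int_2^{1/\ell}\Bigl(Jf_{mn}'^{\,2}+\frac{V_{mn}}Jf_{mn}^2\Bigr)dR,\qquad V_{mn}=\pi^2n^2+\frac{(\alpha+m)(\alpha+m-1)}{R^2}.$$

Let K_ℓ^{mn} be the minimum of the (m,n) integral subject to f_mn(2) = 1. All of this includes the case ℓ = 0.

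**Step 3: the higher modes.** We claim that

$$K_\ell^{mn}\ge(1-4\ell^2)K_0^{mn}\qquad\text{for }(m,n)\ne(0,0).\tag{4}$$

Write V = V_mn. It is nonincreasing, and R²V ≥ 2. Let f₀ be the minimizer for ℓ = 0 and put w = −f₀′/f₀. Then w′ = w² − V and w(2) = K₀^{mn}.

The number w(R) is the least energy on [R,∞) of a function with initial value 1. Testing with an exponential gives 0 ≤ w ≤ √V.

For g = J²w, direct calculation gives

$$\frac VJ+g'-\frac{g^2}J=(1-J)\Bigl[\frac{1+J+J^2}JV+J^2w^2-\frac{2(1+J)w}R\Bigr].$$

The first term in the bracket is at least 3V. The subtracted term is at most 4V/√2 < 3V. So the expression is nonnegative, and completing the square gives

$$Jf'^2+Vf^2/J\ge-(gf^2)'.$$

Integrate, using g(1/ℓ) = 0 and g(2) = (1−4ℓ²)K₀^{mn}. This proves (4).

**Step 4: the lowest mode.** We claim that, for some c > 0 and all small ℓ,

$$K_\ell^{00}\ge K_0^{00}+c\,\ell^{2\alpha-1}.\tag{5}$$

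Put ε = α−1. For ℓ = 0 the minimizer is (R/2)^{−ε}, so K₀^{00} = ε/2.

For ℓ > 0 substitute R = 1/(ℓ cosh r). The integral becomes

$$\ell\int_0^{r_0}\bigl(f_r^2+\varepsilon(\varepsilon+1)f^2\bigr)\cosh r\,dr,\qquad \cosh r_0=\frac1{2\ell}.$$

Hence K_ℓ^{00} = v′(r₀)/(2v(r₀)), where

$$(v'\cosh r)'=\varepsilon(\varepsilon+1)v\cosh r,\qquad v(0)=1,\quad v'(0)=0.$$

We have v ≥ 1. Also v = O(e^{εr}), since the equation converges exponentially to one with characteristic roots ε and −1−ε.

Put W = e^{εr}(v′−εv)cosh r. Then W(0) = −ε and W′ = εe^{(ε−1)r}v. Therefore

$$\lim_{r\to\infty}W\ge-\varepsilon+\frac{\varepsilon}{1-\varepsilon}>0.$$

It follows that v′/v − ε = W/(e^{εr}v cosh r) is at least a positive multiple of e^{−(1+2ε)r} for large r. This proves (5).

**Step 5: conclusion.** For F ∈ H¹(T₀), write β(F) = F₀₀(2). This functional is bounded on H¹, and it is positive on the ground state u of T₀.

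The form Q₀ is nonnegative and has kernel ℝu. By the spectral gap, it is coercive in H¹ on the L²-orthogonal complement of u. Hence, for some c′ > 0,

$$Q_0(F)+\beta(F)^2\ge c'\|F\|_{H^1}^2.\tag{6}$$

Suppose that λ₀(T_ℓ) ≤ λ_A. Then the positive ground state f of T_ℓ lies in H¹ and satisfies Q_ℓ(f) ≤ 0. Define F ≠ 0 to be f∘Ψ on the body of T₀, and extend it to the neck so as to minimize Q₀^{neck}. Thus

$$Q_0^{\rm neck}(F)=\sum_{m,n} K_0^{mn}f_{mn}(2)^2.$$

Step 1 and inequalities (4)–(6) give, for small ℓ,

$$0\ge Q_\ell(f)\ge Q_0(F)+c\ell^{2\alpha-1}\beta(F)^2-C\ell^2\|F\|_{H^1}^2\ge\bigl(cc'\ell^{2\alpha-1}-C\ell^2\bigr)\|F\|_{H^1}^2.$$

Since 2α−1 < 2, this is impossible for small ℓ. ∎

## 5. An acylindrical manifold below the gasket

Fix an integer p ≥ 3 so large that Proposition 4.1 holds with sinh(ℓ/2) = h = 1/p. We will choose, in this order, a radius R, an integer C, an integer n together with a pairing of faces, and a small angle θ = π/k.

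### 5.1 Two model groups

For small θ ≥ 0, let D_a be the disc with center a+ih and radius h/cos(θ/2). It meets both its complex conjugate D̄_a and D_{a+2h} at angle θ. Define c > 0 and κ > 1 by

$$c^2=1-h^2\tan^2(\theta/2),\qquad \sinh(\tfrac12\log\kappa)=h/c.$$

Then D₁ is orthogonal to |z| = c and meets κD₁ at angle θ. At θ = 0 we have c = 1 and κ = e^ℓ.

Let S be the group generated by z ↦ κz and the reflections in the two coordinate axes. Call the discs sD₁, for s ∈ S, the *ladder discs*. If s dilates by κ^j, the *index* of sD₁ is j. There are four discs of each index. They form two ladders, along the positive and negative real axes. Let B be the polyhedron of all the ladder discs.

For θ = π/k or θ = 0, define two groups.

- Take the reflection group of ∂D₁, ∂D̄₁, the imaginary axis and the circles |z| = cκ^{±1/2}. Its angles are θ, θ/2 and π/2, and at θ = 0 its chamber is T_ℓ. Let **G** be its index-four extension by the reflections in the real axis and in |z| = c. Then G contains S and the reflections in all ladder discs.
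- Let **L** be the reflection group of the finite straight ladder consisting of D_a and D̄_a for a = −1, −1+2h, …, 1.

At θ = 0, the group L lies in the Apollonian group generated by reflections in ∂D₁, ∂D̄₁ and the lines Re z = 1±h. The index is infinite, since the limit set of L omits ∞. The Apollonian ground state is therefore a positive λ_A-eigenfunction on ℍ³/L that is not square integrable. The facts in §2 give λ₀(L) > λ_A.

By Proposition 4.1 and Lemma 2.2, there is λ′ > λ_A such that

$$\lambda_0(G)\ge\lambda',\qquad \lambda_0(L)\ge\lambda'\tag{7}$$

for all small θ = π/k. Fix R with λ′ − 32/R² > λ_A.

### 5.2 A closed ladder and its face pairings

For large n, consider the following discs:

- the ladder discs of index 0,…,n;
- the *inner caps*, which are the discs defining L that have |a| < 1;
- the *outer caps*, which are the images of the inner caps under inversion in |z| = cκ^{n/2}.

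This inversion exchanges the indices j and n−j. The caps join the two ladders at both ends, forming one closed ladder along the extended real axis.

For small θ, the intersection graph is the prism graph with m = 2(n+p) rungs, and all angles equal θ. There are m four-sided gaps and two m-sided gaps. Let P be the polyhedron of these discs. We use the same name for a disc and its face. Each face has three edges, corresponding to one rung and two rails of the prism.

Let ι be any involution of the set of ladder discs of index 1,…,n−1. If E = sD₁ and ιE = s′D₁, pair these faces by

$$\gamma_E=s's^{-1}r_E\in G,$$

where r_E is the reflection in ∂E. This carries the face E onto the face ιE, and γ_{ιE} = γ_E^{−1}. Pair every other face with itself by reflection. Let Γ be the group generated by all the pairings.

**Lemma 5.1.** *Given n and ι, let k be sufficiently large and divisible. Then Γ is convex cocompact with fundamental polyhedron P, and a finite-index subgroup uniformizes an acylindrical manifold.*

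*Proof.* On its face, each pairing agrees with an element of S. An element of S preserving an edge of B is either the identity or complex conjugation, and it fixes that edge pointwise. At an edge of a cap, both faces are paired by reflections. So every edge cycle transformation fixes its edge pointwise.

The angle sum of a cycle is qθ, where the cycle length q depends only on the combinatorics. Take k divisible by all these lengths. Then each angle sum is a submultiple of 2π. There are no tangencies, so Poincaré's theorem shows that Γ is convex cocompact with fundamental polyhedron P. It also gives a presentation that depends only on the combinatorics and on k.

We now realize the same presentation with round boundary. Take a ring of m equal discs with dihedral symmetry about 0. Arrange that consecutive discs meet at angle θ, and that each meets the exterior of the unit disc at angle θ/2. Add their inversions in the unit circle. The resulting polyhedron P′ has the same combinatorics and angles as P.

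The symmetry group of P′ has order 4m. It acts simply transitively on pairs consisting of a face and one of its rail edges. Our pairings preserve rungs and rails, so each is realized combinatorially on P′ by a symmetry composed with a face reflection.

A cycle transformation for P′ acts on its edge as a symmetry of finite order. It preserves both ends, because the corresponding transformation for P does. Hence it fixes the edge pointwise. Poincaré's theorem gives a convex cocompact group Γ′ ≅ Γ. Both Γ′ and the reflection group of P′ have finite index in the group generated by the reflections and symmetries of P′.

Each gap of P′ has a dihedral symmetry group that is transitive on its sides. Move the common fixed points of this group to 0 and ∞, with 0 in the gap. A circle centered at 0 is then orthogonal to all the sides, so the gap is a compact geodesic polygon in a round disc. Thus all components of Ω(Γ′) are round discs, and Lemma 2.3 applies. ∎

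### 5.3 Choosing the pairing

Define the *level* of ξ ∈ ℍ³ to be log_κ|ξ|. For small θ, the half-space of a ladder disc of index j has levels in [j−1, j+1]. Inner cap half-spaces have level at most 1, and outer ones have level at least n−1.

There is an integer C, independent of n and of small θ, with the following properties.

**(a)** A path of length at most R changes level by at most C−2.

**(b)** Consider a billiard path in B of length at most R. Suppose that it starts on a face of positive index, within distance R of an inner cap half-space. Then it has at most C bounces, counting its initial point.

Property (a) holds because log|ξ| is 1-Lipschitz.

For (b), the closed inner caps are disjoint from the closure of the union of the ladder discs of positive index, uniformly for small θ. So the possible initial points lie in a fixed compact subset of ℍ³, and so do the paths. At θ = 0, the faces of B are disjoint, locally finite planes. Within a fixed compact set they therefore remain a definite distance apart for small θ. This bounds the number of bounces. By inversion, (b) also holds for the outer caps and faces of index less than n.

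We construct ι in C rounds. Let F₁ consist of the ladder discs with index in [1,C] ∪ [n−C,n−1]. In round i, assign to each E ∈ F_i a new ladder disc, its *partner*. Choose the indices of all partners to be more than 3C from each other and from 0 and n. Let F_{i+1} consist of the ladder discs, other than partners, whose index is within C of that of a partner chosen in round i.

The total number of partners is bounded in terms of C, so these choices are possible for large n. Fix such an n. The sets F_i are pairwise disjoint and contain no partners. Let ι exchange each member of F₁∪…∪F_C with its partner and fix all other discs. Finally, choose θ = π/k so that (7), (a), (b) and Lemma 5.1 hold.

Let Z_in and Z_out be the unions of the inner and outer cap faces of P.

**Lemma 5.2.** *Every Γ-translate of Z_out is at distance at least R from Z_in. If dist(Z_in, γZ_in) < R, then γ ∈ L. The corresponding statement holds for Z_out and the inverted copy of L.*

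*Proof.* Take a segment of length less than R from Z_in to a translate of a cap face. Perturb it to avoid edges, and fold it into P using the pairings. If the folded path meets only inner caps and faces of index 0, then all the pairings used lie in L, and we are done.

Otherwise, let E₁ be the first other face that it meets, at a point ξ. Up to ξ, the folded path is continuous. So ξ is within R of Z_in, and (a) gives E₁ ∈ F₁.

Suppose that the path leaves P through E_i ∈ F_i, with i ≤ C. It re-enters through the partner ιE_i. By (a), the next leg stays at levels where P and B coincide, and in particular it meets no cap. If it ends on a face E_{i+1}, that face differs from ιE_i and has index within C of it. Hence E_{i+1} ∈ F_{i+1}.

Each pairing is a reflection followed by an element of S, and S preserves B. After moving these legs by elements of S, we can therefore assemble them into a billiard path in B starting at ξ. By (b), there are at most C crossings. So the induction covers the entire remaining path, which never reaches a cap. This is a contradiction.

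The argument starting from Z_out is the same. ∎

### 5.4 Proof of the upper bound in Theorem A

Let Y = ℍ³/Γ, and let Z ⊂ Y be the image of the closed cap faces. Put U₁ = Y∖Z, and let U₂ be the open R/2-neighborhood of Z. Every ball of radius R/4 lies in U₁ or U₂.

All pairings of faces other than caps belong to G. A positive G-invariant eigenfunction with eigenvalue λ₀(G), restricted to P, therefore descends to a smooth eigenfunction on the orbifold U₁. Thus λ₀(U₁) ≥ λ′.

By Lemma 5.2, U₂ is the disjoint union of two sets, each isometric to an open subset of ℍ³/L. Thus λ₀(U₂) ≥ λ′.

Lemma 2.1 now gives

$$\lambda_0(\Gamma)\ge\lambda'-32/R^2>\lambda_A.$$

Hence δ(Γ) < α. By Lemma 5.1, δ\* < α. ∎

## 6. The geodesic structure can be far from minimal

Call a pattern *cubic* if its discs have disjoint interiors and each is tangent to exactly three others. To *refine* it, replace each disc D by the three mutually tangent discs inside D that touch ∂D at its three tangency points. The result is again cubic, and none of its discs touches one of its own H-translates. Its contact graph depends only on the previous contact graph. Write 𝒟ⁿ for the n-th refinement.

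The reflections in ∂D and its three children generate an Apollonian group. All descendants of D are bounded by walls of this group. So their diameters tend to zero, and the union of the n-th generation decreases to a subset of a gasket, which has zero area.

**Lemma 6.1.** *For a cubic pattern 𝒟,*

$$\liminf_n\lambda_0(\Gamma(H,\mathcal D^n))\ge\min(\lambda_0(H),\lambda_A).$$

*Proof.* After one refinement, assume that no disc touches its own translates. Fix R. We claim that, for large n, the half-spaces of 𝒟ⁿ meeting any given R-ball either all descend from one disc of 𝒟, or are just two tangent half-spaces.

Suppose that this fails for balls with centers x_n, where n → ∞. Translate by H and pass to a subsequence. Since descendants shrink and 𝒟 is locally finite in Ω(H), the balls meet descendants of two fixed discs D and D′, and x_n tends to their tangency point.

Put that point at ∞, with D and D′ the half-planes ±Re z ≥ a. The other discs of 𝒟 lie in a bounded set. The n-th generation descendants of D and D′ consist of two half-planes and of discs in a fixed horizontal strip. So all but two half-spaces of 𝒟ⁿ lie in a fixed set {|Im z| ≤ b, t ≤ b}.

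Our balls must meet this set, so x_n has bounded height and bounded imaginary part. They also meet both Re z ≥ a and Re z ≤ −a, so x_n has bounded real part. This contradicts x_n → ∞ and proves the claim.

Sort the R-balls in the quotient polyhedron into three kinds:

- those meeting no face;
- those meeting faces that all descend from one given disc of 𝒟;
- those meeting just the two faces at one given tangency of 𝒟.

Take one union of balls for the first kind, and one for each orbit of discs or tangencies. The number of resulting open sets does not depend on n or R.

The first set is an open subset of ℍ³/H. For large n, each of the others lies in an arbitrarily small neighborhood of an embedded closed disc, or a point, in the conformal boundary. It is therefore isometric to an open subset of the chamber of a subgroup of an Apollonian group, or of an infinite dihedral group. The three kinds thus have λ₀ at least λ₀(H), λ_A and 1, respectively. Apply Lemma 2.1 and let R → ∞. ∎

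**Proof of Theorem C.** We may assume that η is small.

**Step 1: a round pattern of large dimension.** Quasi-Fuchsian closed surface groups have dimensions arbitrarily close to 2 [BJ]. By Brooks's theorem [Br], a dense set of these groups admits an invariant circle packing of the domain of discontinuity, with finitely many orbits and only triangular gaps. Choose such a group H₀ with δ(H₀) > 2−η, and call the packing 𝒫.

The discs circumscribing the gaps form a cubic pattern 𝒟, the *dual* of 𝒫. Each is orthogonal to the three discs around its gap. Moreover, 𝒟ⁿ is dual to the packing 𝒫ⁿ obtained by inscribing a disc in every gap n times.

**Step 2: the same combinatorics with small dimension.** Let μ be an H₀-invariant Beltrami coefficient that deforms H₀ to a Fuchsian group. Restrict μ to the gaps of 𝒟^m and extend it invariantly under Γ(H₀,𝒟^m), by zero on the limit set. The resulting coefficients have norm at most ‖μ‖_∞ and converge to μ almost everywhere.

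For large m, the associated quasiconformal map therefore conjugates H₀ to a group H₁ with δ(H₁) < α. It conjugates the reflections to reflections, so it carries 𝒟^m to a cubic pattern ℰ for H₁. By Lemma 6.1, we can fix n ≥ 1 with

$$\lambda_0(\Gamma(H_1,\mathcal E^n))>(\alpha+\eta)(2-\alpha-\eta).\tag{8}$$

The contact graphs of ℰⁿ and 𝒟^{m+n} are equivariantly isomorphic. It remains to replace the tangencies by angles π/k in both patterns.

**Step 3: removing the cusps of ℰⁿ.** Represent discs by unit spacelike vectors in ℝ^{3,1}. If v has tangent neighbors v₁, v₂, v₃, the null vectors v+v_i represent three distinct points of its circle. They form a basis of v^⊥. Hence the three inner products with the v_i are local coordinates on the space of discs near v.

Go once through the finitely many H₁-orbits of discs. Move each orbit so that its inner products with its current neighbors equal −cos(π/k). For large k this is possible by the inverse function theorem, and all the movements tend to zero as k → ∞. Each angle is correct once the second of its two discs has been moved.

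The resulting group Γ_k is convex cocompact. By (8) and Lemma 2.2, δ(Γ_k) < α+η for large k.

**Step 4: removing the cusps of the round pattern.** Let Ĝ be generated by H₀ and the reflections in both 𝒫^{m+n} and 𝒟^{m+n}. This is a lattice, whose cusps come from the tangency points. Counting the two kinds of reflections modulo 2 defines a homomorphism Ĝ → (ℤ/2)². Its kernel G₀ is torsion-free and preserves orientation.

Each cusp group of G₀ has a basis rr′, ss′, where r and r′ are reflections in tangent dual discs and s and s′ are reflections in tangent packing discs. Apply Thurston's Dehn surgery theorem [Th] with coefficient (k,0) on each slope rr′. For large k, it gives representations ρ_k of G₀ onto cocompact lattices, converging to the inclusion. Each ρ_k(rr′) is a rotation through 2π/k, and the elements (rr′)^k normally generate the kernel.

This kernel is normal in Ĝ, so Mostow rigidity extends ρ_k to Ĝ. The extensions also converge to the inclusion, because ρ_k(g) carries the attracting fixed point of ρ_k(γ) to that of ρ_k(gγg⁻¹) for loxodromic γ ∈ G₀.

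For large k, the group H_k′ = ρ_k(H₀) is thus quasi-Fuchsian of dimension greater than 2−η. The reflections are sent to reflections in nearby circles. The deformed dual discs form a pattern 𝒟′ for H_k′, with the same graph and with angles π/k. Orthogonality to the deformed packing circles persists, since the corresponding reflections commute. Each gap of 𝒟′ is therefore a compact geodesic polygon in a deformed packing disc.

Hence Γ_k′ = Γ(H_k′,𝒟′) is convex cocompact, all components of Ω(Γ_k′) are round discs, and δ(Γ_k′) ≥ δ(H_k′) > 2−η. The groups Γ_k and Γ_k′ are the same semidirect product of a Coxeter group with a surface group. Lemma 2.3 completes the proof. ∎
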